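\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Stability conditions and two-dimensional Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LR}{\Lambda_{\R}}
\newcommand{\Oreg}{\Omega^{\mathrm{reg}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Stab}{\operatorname{Stab}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We show that every connected component of the space of stability conditions on a two-dimensional Calabi--Yau category covers the complement of a set of root hyperplanes in a period domain. For numerical stability conditions on an indecomposable category only three kinds of domain occur: an ADE Cartan algebra, a complexified Tits cone, and the domain of positive planes in a lattice of signature $(2,\rho)$. In particular, a smooth and proper category of this kind satisfies the Hodge index theorem as soon as it has one stability condition.
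\end{abstract}

\maketitle

\section{Introduction}

Bridgeland described a component of the space of stability conditions for K3 surfaces \cite{Br2} and for Kleinian singularities \cite{Br3}. In both cases it covers the complement of the root hyperplanes in a simple domain, and the deck transformations come from spherical twists. The same answer has since been found for several other Calabi--Yau categories of dimension two, each time by an argument using the geometry or representation theory of the example.

In this paper we prove the covering theorem for all such categories and for all components. We then classify the domains which can appear. For numerical stability conditions there are no types of domain beyond those already known.

\subsection{}
Let $k$ be an algebraically closed field. Throughout, $\D$ is the homotopy category of a small pretriangulated dg category over $k$. We assume that $\D\neq0$, that $\bigoplus_i\Hom^i(E,F)$ is finite-dimensional for all $E$ and $F$, that $[2]$ is a Serre functor, and that the Euler form $\chi$ is even. The last condition follows from the usual graded symmetry of the Serre pairing if $\operatorname{char}k\neq2$.

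Fix a surjection from $K(\D)$ onto a free abelian group $\Lambda$ of finite rank, such that the Mukai form $(-,-)=-\chi(-,-)$ descends to $\Lambda$. Let $N\subset\LR$ be the kernel of this form. The most important case is the \emph{numerical case} $N=0$, in which $\Lambda$ is the numerical Grothendieck group. We write $\Stab(\D)$ for the manifold of stability conditions with the support property with respect to $\Lambda$, and
\[\ZZ\colon\Stab(\D)\longrightarrow\Hom(\Lambda,\C)=\Hom_{\R}(\LR,\C)\]
for the central charge map.

Let $\Sigma\subset\Stab(\D)$ be any connected component. Define $R\subset\Lambda$ to be the set of classes of objects which are stable at some point of $\Sigma$, and let $\bar R$ be the closure of $\R_{\geq0}\cdot R$ in $\LR$. The real roots and the imaginary directions are
\[\Delta=\{\delta\in R:(\delta,\delta)=-2\},\qquad J=\{x\in\bar R:(x,x)\geq0\}.\]
The Weyl group $W$ is generated by the reflections $s_\delta(x)=x+(x,\delta)\delta$ for $\delta\in\Delta$.

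\begin{thm}\label{cover}
Let $\Sigma$ be a connected component of $\Stab(\D)$.
\begin{itemize}
\item[(a)] For every $\sigma\in\Sigma$ and $v\in R$ there is a $\sigma$-semistable object of class $v$.
\item[(b)] The image $\ZZ(\Sigma)$ lies in a connected component $\Omega$ of the open set $\{Z:\ker Z\cap J=0\}$. The hyperplanes $Z(\delta)=0$, for $\delta\in\Delta$, are locally finite in $\Omega$. If $\Oreg\subset\Omega$ is their complement, then $\ZZ\colon\Sigma\to\Oreg$ is a surjective covering map.
\item[(c)] If $S$ is spherical and is stable at some point of $\Sigma$, then the twist functor $\Phi_S$ preserves $\Sigma$.
\end{itemize}
\end{thm}

\subsection{}
Call $\Sigma$ \emph{irreducible} if $R\setminus N$ spans $\LR$ and is not a union of two non-empty mutually orthogonal subsets. In the numerical case this holds whenever $\D$ is indecomposable, and every component is a product of irreducible ones (Lemma \ref{split}).

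If $\A\subset\D$ is a heart of finite length, its \emph{Tits cone} is the union of the $W$-translates of
\[\{X\in\Hom(\Lambda,\R):X(S)\geq0\text{ for all simple }S\in\A\}.\]
Our main result is the following classification.

\begin{thm}\label{class}
Suppose that $\Sigma$ is irreducible, and that the Mukai form is either nondegenerate or negative semi-definite. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] \emph{(ADE type)} The form is negative semi-definite, $\dim N\leq2$, and the image of $\Delta$ in $\LR/N$ is an irreducible ADE root system. The domain $\Omega$ is a connected component of $\{Z:\ker Z\cap N=0\}$.
\item[(ii)] \emph{(Kac--Moody type)} The form is not negative semi-definite, and $\Sigma$ contains a stability condition with real central charge. Its heart has finite length, and
\[\Omega=\C^*\cdot\{Z:\Re Z\in T\},\]
where $T$ is the interior of the Tits cone of this heart.
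\item[(iii)] \emph{(K3 type)} The form is nondegenerate of signature $(2,\rho)$ for some $\rho\geq0$, and $\Omega$ is one of the two components of
\[\{Z:\Re Z\text{ and }\Im Z\text{ span a positive definite plane}\}.\]
\end{itemize}
In each case the covering $\Sigma\to\Oreg$ is Galois. Its group of deck transformations is generated by $[2]$ and the functors $\Phi_S^2$, with $S$ as in Theorem \ref{cover}(c).
\end{thm}

In type (i) the cases $\dim N=0,1,2$ correspond to finite, affine and elliptic root systems. The first two occur for the categories of \cite{Br3}, and the third in work of Rota \cite{Ro}. Type (ii) was found by Ikeda \cite{Ik} for preprojective algebras. Type (iii) is known for K3 and abelian surfaces \cite{Br2}, for their twisted versions \cite{HMS}, and for the Kuznetsov components of cubic fourfolds \cite{BL} and Gushel--Mukai varieties \cite{PPZ}.

Some hypothesis on the form is needed. Take $\D$ to be the category of complexes supported at finitely many points of a smooth surface. The Euler form vanishes, so we may send the skyscraper sheaves to arbitrary nonzero generators of $\Lambda$. Then $\Omega$ can be the complement of any essential rational hyperplane arrangement.

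\subsection{}
A category is saturated if every cohomological functor of finite type on it is representable. This holds for smooth and proper categories, and in particular for admissible subcategories of derived categories of smooth projective varieties \cite{BV}. Such categories can only be of K3 type.

\begin{cor}\label{hodge}
Suppose that $\D$ is saturated and indecomposable, that $N=0$, and that $\Stab(\D)$ is non-empty. Then $\Lambda$ has signature $(2,\rho)$, and every component $\Sigma$ of $\Stab(\D)$ is of K3 type. Moreover, every $v\in\Lambda$ with $(v,v)>0$ has a positive multiple which is the class of a $\sigma$-semistable object for each $\sigma\in\Sigma$.
\end{cor}

Thus the Hodge index theorem for a noncommutative K3 or abelian surface follows from the existence of a single stability condition. So does a weak form of the Mukai--Yoshioka existence theorem \cite{Yo}. The next result needs neither smoothness nor indecomposability.

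\begin{cor}\label{contr}
If $N=0$ and $\D$ has no spherical objects, then every connected component of $\Stab(\D)$ is contractible.
\end{cor}

We do not prove that $\Sigma$ is simply-connected when spherical objects are present. Theorem \ref{class} reduces that question to the three types. In types (i) and (ii) it is closely related to the $K(\pi,1)$ conjecture for Artin groups, on which see \cite{OA}. In type (iii) a proof of contractibility has been announced by Fan, Lee and Li \cite{FLL}, who take the signature and the covering property as hypotheses. Corollary \ref{hodge} supplies both, except that $\Delta$ need not contain every class of square $-2$, as abelian surfaces show.

For complex twisted K3 surfaces, Ouchi \cite{Ou} has shown that all components are isomorphic to the distinguished one, which gives the covering property for every component in that case. He refers to a preprint of Baji on deformations of 2-Calabi--Yau categories, which we have not been able to consult.

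\subsection{}
The proof of Theorem \ref{cover}(a) is modelled on the theorems of Kac \cite{Ka} and Crawley-Boevey \cite{CB} about quivers. We reflect a class into the fundamental region and then use an inequality of Kac. The usual dimension count is replaced by a minimisation argument, so no moduli spaces are needed. For K3 surfaces, invariance under wall-crossing goes back to Toda \cite{To}. In characteristic zero, the local relation between 2-Calabi--Yau categories and preprojective algebras is made precise in \cite{Da}.

The same reflections show that two imaginary classes of equal phase have non-negative Mukai pairing. Since this holds at every point of $\Omega$, the domain is preserved by all the linear maps $x\mapsto x+t(u,x)u$ with $u$ imaginary and $t\geq0$. Very few domains have this property, and this is what gives Theorem \ref{class}.

\section{Background}

\subsection{}
We use the same letter for an object and its class in $\Lambda$. Let $\A\subset\D$ be the heart of a bounded t-structure. For $E,F\in\A$, Serre duality gives
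\begin{equation}\label{euler}
(E,F)=\dim\Hom^1(E,F)-\dim\Hom(E,F)-\dim\Hom(F,E).
\end{equation}
Thus non-isomorphic simple objects satisfy $(S,S')=\dim\Hom^1(S,S')\geq0$. Since the form is even, a simple object $S$ either has $(S,S)\geq0$, or is spherical with $(S,S)=-2$. In particular, if $S$ is simple and $(S,E)<0$ for some $E\in\A$, then $S$ is spherical.

A spherical object $S$ has a twist autoequivalence $\Phi_S$ \cite{ST}, with triangles
\[\Hom^\bullet(S,E)\otimes S\to E\to\Phi_S(E),\qquad \Phi_S^{-1}(E)\to E\to\Hom^\bullet(E,S)^*\otimes S.\]
It sends $S$ to $S[-1]$ and acts on $\Lambda$ by the reflection $s_S$.

\begin{lemma}\label{twist}
Let $S\in\A$ be simple and spherical, and take $E\in\A$. Then $\Phi_S(E)$ has cohomology only in degrees $0$ and $1$, with $H^1=\Hom(E,S)^*\otimes S$. Similarly $\Phi_S^{-1}(E)$ has cohomology only in degrees $-1$ and $0$, with $H^{-1}=\Hom(S,E)\otimes S$.
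\end{lemma}

\begin{proof}
As $S$ is simple, $\Hom(S,E)\otimes S\to E$ is injective and $E\to\Hom(E,S)^*\otimes S$ is surjective. Now take the long exact sequences of the two triangles and apply Serre duality.
\end{proof}

\subsection{}
Our notation for stability conditions $\sigma=(Z,\P)$ follows \cite{Br1}. Fix a Euclidean norm on $\LR$. The support property says that there is a constant $c>0$ with $|Z(E)|\geq c\|E\|$ for all semistable $E$. It implies that only finitely many classes of semistable objects have $|Z|$ below a given bound. Each $\P(\phi)$ has finite length and is a Serre subcategory of the heart $\P((\phi-1,\phi])$, so the remarks above apply to stable objects.

We shall use the following form of the deformation theorem.
\begin{equation}\label{deform}
\parbox{0.85\textwidth}{If $\sigma=(Z,\P)$ has support constant $c$, then $\ZZ$ has a continuous section through $\sigma$ over the ball $\{Z':\|Z'-Z\|<c\}$.}
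\end{equation}
This is \cite[Theorem 1.2]{Ba} applied to the quadratic form $|Z(x)|^2-c^2\|x\|^2$.

Take $\theta\in\Hom(\Lambda,\R)$. Following King \cite{Ki}, a nonzero object $E\in\P(\phi)$ is $\theta$-semistable if $\theta(E)=0$ and $\theta(A)\leq0$ for all subobjects $A\subset E$. It is $\theta$-stable if the inequality is strict for $0\neq A\neq E$. The next two lemmas are standard (compare \cite[Section 9]{Br2} and \cite{Ba}).

\begin{lemma}\label{local}
Fix $\sigma_0=(Z_0,\P_0)$ and $v\in\Lambda$. For all $\sigma=(Z,\P)$ sufficiently close to $\sigma_0$, an object $E$ of class $v$ is $\sigma$-(semi)stable if and only if it lies in some $\P_0(\phi)$ and is $\theta_\sigma$-(semi)stable there, where $\theta_\sigma=\Im\big(Z(-)/Z(v)\big)$. In particular, stability of an object is an open condition.
\end{lemma}

\begin{proof}
If $Z_0(v)=0$ there are no semistable objects of class $v$ near $\sigma_0$. Otherwise, consider the finitely many classes of $\sigma_0$-semistable objects with $|Z_0|\leq2|Z_0(v)|$. Choose $0<\epsilon<\frac16$ so that none of their central charges makes a nonzero angle of less than $2\pi\epsilon$ with $Z_0(v)$. Assume that the slicings of $\sigma$ and $\sigma_0$ are at distance less than $\epsilon$.

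Suppose $E$ is semistable for either $\sigma$ or $\sigma_0$. Then its $\sigma$-stable factors lie in $\P_0((\phi-2\epsilon,\phi+2\epsilon))$, for some $\phi$ with $Z_0(v)\in\R_{>0}e^{i\pi\phi}$. Their $\sigma_0$-semistable factors have $|Z_0|\leq2|Z_0(v)|$, and so have phase exactly $\phi$. Hence the filtration of $E$ by $\sigma$-stable factors is a filtration in $\P_0(\phi)$. The same applies to any subobject of $E$ in $\P_0(\phi)$. The sign of $\theta_\sigma$ compares the $\sigma$-phase of such a subobject with that of $E$, and the result follows.
\end{proof}

\begin{lemma}\label{heart}
The heart $\P((0,1])$ is constant along any path in $\Stab(\D)$ on which $\Im Z$ is constant.
\end{lemma}

\begin{proof}
Let $\P$ and $\P'$ be slicings on the path at distance less than $\frac14$. For $E\in\P((0,1])$ take the triangle $A\to E\to B$ with $A\in\P'((1,\frac54))$ and $B\in\P'(\leq1)$. Then $A\in\P(>\frac34)$. Also $A\in\P(\leq1)$, since it is an extension of $E$ by $B[-1]$. So $\Im Z(A)\geq0$, which forces $A=0$. Thus $\P(\leq1)\subset\P'(\leq1)$, and by symmetry they are equal.
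\end{proof}

\section{The results}

We start by studying objects of a single phase. This gives the covering theorem, and also a positivity property of $\Omega$ from which the classification follows by linear algebra.

\subsection{}
In this subsection we fix a stability condition and a phase, and put $\P=\P(\phi)$.

\begin{lemma}\label{fund}
Let $E\in\P$ be indecomposable, and suppose that $(S,E)\geq0$ for every simple factor $S$ of $E$. If $\theta(E)=0$, then there is a $\theta$-semistable object of $\P$ with the same class as $E$.
\end{lemma}

\begin{proof}
Let $S_1,\dots,S_r$ be the distinct simple factors of $E$, with multiplicities $d_i$. For $i\neq j$ put $c_{ij}=d_id_j(S_i,S_j)\geq0$. Since $E$ is indecomposable, the graph with an edge whenever $c_{ij}>0$ is connected.

Consider pairs $A\subset X$, where $X\in\P$ has the same simple factors and multiplicities as $E$, and $A$ is minimal among the subobjects of $X$ on which $\theta$ takes its largest value. Choose a pair for which $\theta(A)$ is as small as possible and, subject to this, the length of $A$ is as large as possible. If $\theta(A)=0$ then $X$ is $\theta$-semistable. So suppose $\theta(A)>0$, and put $B=X/A$.

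Let $x_id_i$ be the multiplicity of $S_i$ in $A$, so that $0\leq x_i\leq1$. As in \cite{Ka} we have
\[(A,B)=\sum_i x_i(1-x_i)\,d_i\,(S_i,E)+\sum_{i<j}c_{ij}(x_i-x_j)^2.\]
The $x_i$ are not all equal because $\theta(A)>0=\theta(E)$. Hence $(A,B)>0$, and by \eqref{euler} there is a non-split extension in the opposite order,
\[0\longrightarrow B\longrightarrow X'\longrightarrow A\longrightarrow0.\]
Complete $X'$ to a pair $A'\subset X'$, and let $A''$ be the image of $A'$ in $A$. Every subobject of $B$ has $\theta\leq0$, so
\[\theta(A)\leq\theta(A')=\theta(A'\cap B)+\theta(A'')\leq\theta(A'')\leq\theta(A).\]
Thus equality holds throughout, and $A''=A$ by minimality. The extension does not split, so $A'\cap B\neq0$. Then $A'$ is longer than $A$, a contradiction.
\end{proof}

For preprojective algebras the next lemma can be found in \cite{SY,BKT}.

\begin{lemma}\label{refl}
Let $S\in\P$ be simple and spherical with $\theta(S)\neq0$. If $\P$ contains a $\theta$-semistable object of class $v$, then it contains a $(\theta\circ s_S)$-semistable object of class $s_S(v)$.
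\end{lemma}

\begin{proof}
Let $E$ be $\theta$-semistable, and suppose $\theta(S)<0$. Then $\Hom(E,S)=0$, so $E'=\Phi_S(E)$ lies in $\P$ by Lemma \ref{twist}. Also $\Hom(S,E')=\Hom(S[1],E)=0$. For any subobject $A'\subset E'$ it follows that $A=\Phi_S^{-1}(A')$ lies in $\P$. The kernel of the induced map $A\to E$ is $H^{-1}(\Phi_S^{-1}(E'/A'))$, which is a sum of copies of $S$. Hence $\theta(s_S(A'))=\theta(A)\leq0$, as required.

If $\theta(S)>0$ the argument is dual, using $\Phi_S^{-1}(E)$ and its quotients.
\end{proof}

Say that $\theta$ is \emph{generic for} a nonzero class $v$ if its kernel in $\Lambda$ consists precisely of the classes proportional to $v$. Call $v$ \emph{persistent} in $\P$ if for every such $\theta$ there is a $\theta$-semistable object of class $v$.

\begin{prop}\label{persist}
If $\P$ contains a $\theta$-semistable object of class $v$ for one $\theta$ which is generic for $v$, then $v$ is persistent. If $v$ is persistent and is not proportional to the class of a spherical simple $S$, then $s_S(v)$ is persistent.
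\end{prop}

\begin{proof}
The second statement is immediate from Lemma \ref{refl}. We prove the first by induction on $|Z(v)|$. The $\theta$-stable factors of a $\theta$-semistable object of class $v$ have classes proportional to $v$. Taking direct sums, we may therefore assume that $v$ is the class of a $\theta$-stable object $E$. We may also assume that $E$ is not simple.

If $(S,v)\geq0$ for all simple factors $S$ of $E$, apply Lemma \ref{fund}. Otherwise there is a spherical simple $S$ with $(S,v)<0$. By \eqref{euler} it is a subobject or a quotient of $E$. So $\theta(S)\neq0$, and $S$ is not proportional to $v$. By Lemma \ref{refl} there is a $(\theta\circ s_S)$-semistable object of class $s_S(v)=v+(v,S)S$. This has smaller $|Z|$, so $s_S(v)$ is persistent. By the second statement, so is $v$.
\end{proof}

\subsection{}
Call a stability condition \emph{generic} if $Z(v)$ and $Z(w)$ are linearly independent over $\R$ whenever $v,w\in\Lambda$ are linearly independent. Generic points are dense in $\Sigma$.

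\begin{prop}\label{invar}
The set $M\subset\Lambda$ of classes of $\sigma$-semistable objects is the same for all generic $\sigma\in\Sigma$, and it contains $R$. For any $\sigma\in\Sigma$ and $v\in M$, the class $v$ is persistent in some $\P(\phi)$.
\end{prop}

\begin{proof}
Fix $v\in\Lambda$ and $\sigma_0\in\Sigma$, and take a neighbourhood $U$ of $\sigma_0$ as in Lemma \ref{local}. Suppose there is a semistable object of class $v$ at a generic point $\sigma\in U$. Then $\theta_\sigma$ is generic for $v$, so by Proposition \ref{persist} the class $v$ is persistent in some $\P_0(\phi)$. It follows that there is a semistable object of class $v$ at every generic point of $U$. Since $\Sigma$ is connected, $M$ is well-defined, and we have also proved the last claim. Finally $R\subset M$ because stability is open.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{cover}(a) and (b).}
Part (a) is contained in Proposition \ref{invar}. Together with the support property, it shows that the central charge of any $\sigma\in\Sigma$ has no zeros on $\bar R\setminus0$. This defines $\Omega$ and gives $\ZZ(\Sigma)\subset\Oreg$.

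Every element of $R\setminus\Delta$ has non-negative square, and the limit directions of any infinite subset of $\Delta$ are isotropic. Hence $\bar R=J\cup\R_{>0}\Delta$, and these limit directions lie in $J$. The root hyperplanes are therefore locally finite in $\Omega$. In particular $\Oreg$ is open and connected.

Since $\bar R$ is a closed cone, each point of $\Oreg$ is the centre of a ball $B\subset\Oreg$ with a constant $c>0$ such that $|Z(x)|\geq c\|x\|$ for all $Z\in B$ and $x\in\bar R$. Then $c$ is a support constant for every $\sigma\in\Sigma$ lying over $B$. Shrink $B$ to have diameter less than $c$. By \eqref{deform}, every such $\sigma$ lies on a section over $B$. Thus $B$ is evenly covered, and surjectivity follows from the connectedness of $\Oreg$.
\qed

\subsection{}
We now compare two classes of the same phase.

\begin{lemma}\label{two}
Take $\sigma\in\Sigma$ with support constant $c$, and $u,w\in R$ with $Z(u),Z(w)\in\R_{>0}$.
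\begin{itemize}
\item[(a)] If $u,w\notin\Delta$ then $(u,w)\geq0$.
\item[(b)] If $u\in\Delta$ then $Z(s_u(w))>0$, unless $w\in\Delta$ and $\|w\|\leq C$. The constant $C$ depends only on an upper bound for $Z(u)/c$.
\end{itemize}
\end{lemma}

\begin{proof}
After an even shift, Proposition \ref{invar} shows that $u$ and $w$ are persistent in $\P(0)$.

We prove (a) for all persistent classes of non-negative square. Suppose $(u,w)<0$. Since $w$ is a sum of classes of simples, there is a simple $S$ with $(S,u)<0$, and it is spherical. Neither $u$ nor $w$ is proportional to $S$. So $s_S(u)$ and $s_S(w)$ are persistent and give another counterexample, with $Z(u)$ smaller. This cannot continue indefinitely.

For (b), note that $(u,u)<0$, so there is a spherical simple $S_1$ with $(S_1,u)<0$. Either $u$ is the class of $S_1$, or $s_{S_1}(u)$ is persistent and has smaller central charge. Repeating this we find spherical simples with
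\begin{equation}\label{word}
u=s_{S_1}\cdots s_{S_{m-1}}(S_m)=\sum_{i=1}^m a_iS_i,\qquad a_i\in\Z_{>0}.
\end{equation}
Both $m$ and the norms $\|S_i\|$ are bounded in terms of $Z(u)/c$. Now $s_u$ is a product of $2m-1$ of the reflections $s_{S_i}$. Apply them to $w$ one at a time. The class remains persistent unless at some stage it is proportional to one of the $S_i$. This can only happen if $w\in\Delta$ and $\|w\|$ is bounded as stated.
\end{proof}

It is convenient to enlarge $J$ to the cone
\[I=\{x\in\LR:Z(x)\neq0\text{ for all }Z\in\Omega\}\cup\{0\}.\]
It is closed because $\Omega$ is open, and $I=-I$. Clearly $\Omega$ is also a connected component of $\{Z:\ker Z\cap I=0\}$. Note that $\Omega$ is invariant under multiplication by $\C^*$.

\begin{lemma}\label{hull}
Let $Z\in\Omega$ and $x\in I$ with $Z(x)\in\R_{>0}$. Then $x$ lies in the convex cone generated by $J_Z=\{y\in J:Z(y)\in\R_{\geq0}\}$.
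\end{lemma}

\begin{proof}
This convex cone is closed, since $J_Z$ is closed and $\Re Z$ is positive on $J_Z\setminus0$. If it does not contain $x$, there is a real linear form $\ell$ which is non-negative on $J_Z$ and negative on $x$. For $t\geq0$ the form $Z+t\ell$ has no zeros on $J\setminus0$, so it lies in $\Omega$. But for some $t$ it vanishes on $x$.
\end{proof}

\begin{prop}\label{pos}
Let $Z\in\Omega$ and $y\in I$ with $Z(y)\in\R_{>0}$.
\begin{itemize}
\item[(a)] If $x\in I$ and $Z(x)\in\R_{>0}$ then $(x,y)\geq0$.
\item[(b)] If $\delta\in\Delta$ and $Z(\delta)\in\R_{>0}$ then $Z(s_\delta(y))>0$.
\end{itemize}
In particular $(y,y)\geq0$ for all $y\in I$.
\end{prop}

\begin{proof}
We first prove (a), and the weak inequality in (b). By Lemma \ref{hull} we may assume that $x,y\in J$. In (a) we may also assume that $x$ and $y$ are linearly independent. In (b) the vectors $\delta$ and $y$ are automatically independent. The locus in $\Omega$ where two independent vectors have the same phase is a real hypersurface, and $\Oreg$ meets it in a dense subset. So we may assume that $Z\in\Oreg$.

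Write $y=\lim t_nw_n$ with $t_n>0$ and $w_n\in R$. After passing to a subsequence, either no $w_n$ lies in $\Delta$, or they all do. In the second case $t_n\to0$ because $(y,y)\geq0$, and so $\|w_n\|\to\infty$.

For (b), choose $Z_n\to Z$ with $Z_n(\delta)=Z(\delta)$ and $Z_n(t_nw_n)=Z(y)$. For large $n$ these are central charges of points of $\Sigma$ with a common support constant. Lemma \ref{two}(b) gives $Z_n(s_\delta(w_n))>0$ for large $n$. Hence $Z(s_\delta(y))\geq0$.

For (a), suppose first that $w_n\in\Delta$. Choose $Z_n\to Z$ with $Z_n(x)=Z(x)$ and $Z_n(t_nw_n)=Z(y)$. We have just shown that $Z_n(s_{w_n}(x))\geq0$, that is,
\[(x,t_nw_n)\geq-t_n^2\,Z(x)/Z(y).\]
In the limit $(x,y)\geq0$. By symmetry the only remaining case is when both $x$ and $y$ are limits of multiples of elements of $R\setminus\Delta$. Then we perturb $Z$ in the same way and apply Lemma \ref{two}(a).

Taking $x=y$ and rescaling $Z$ shows that the form is non-negative on $I$. So $y$ and $\delta$ are always independent in (b). If $Z(s_\delta(y))=0$, we could decrease $Z(y)$ slightly while fixing $Z(\delta)$, and this would contradict the weak inequality.
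\end{proof}

For $u\in\LR$ and $t\in\R$ define a linear map of $\LR$ by
\[g_u^t(x)=x+t(u,x)u.\]

\begin{prop}\label{semi}
Suppose that either $u\in I$ and $t\geq0$, or $u\in\Delta$ and $0\leq t\leq1$. Then $Z\circ g_u^t\in\Omega$ for all $Z\in\Omega$. Consequently $g_u^t(I)\subset I$.
\end{prop}

\begin{proof}
By continuity in $t$ it is enough to show that $Z\circ g_u^t$ has no zeros on $I\setminus0$. Suppose $Z(x)+t(u,x)Z(u)=0$ with $0\neq x\in I$. Since $Z(x)\neq0$, we can change the sign of $x$ and rescale $Z$ so that $(u,x)<0$ and $Z(x),Z(u)\in\R_{>0}$. If $u\in I$ this contradicts Proposition \ref{pos}(a). If $u\in\Delta$ it gives $Z(s_u(x))\leq0$, contradicting Proposition \ref{pos}(b).
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{cover}(c).}
Let $\delta$ be the class of $S$. Using openness of stability and the action of $\C$, we may assume that $S$ is stable of phase $0$ at a generic point $\sigma=(Z,\P)$, with $Z(\delta)=1$. Every stable object of phase $0$ has class a positive multiple of $\delta$, so by \eqref{euler} it is isomorphic to $S$.

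For $\zeta\in\C$ put $Z_\zeta=Z+\frac12(1-\zeta)(\delta,-)$. Then $Z_\zeta(\delta)=\zeta$, and $Z_1=Z$ and $Z_{-1}=Z\circ s_\delta$. If $\zeta\in[-1,1]$ then $Z_\zeta\in\Omega$ by Proposition \ref{semi}. It vanishes on no root other than $\pm\delta$, because $\Im Z_\zeta=\Im Z$ and $\sigma$ is generic. By local finiteness the same holds for $\zeta$ near this interval. So for small $\epsilon_0>0$ we can lift to a family $\sigma_\zeta\in\Sigma$, with $\sigma_1=\sigma$, over the simply-connected set
\[\{\zeta\neq0:|\Re\zeta|\leq1,\ 0\leq\Im\zeta\leq\epsilon_0\}.\]
We claim that $\sigma_{-1}=\Phi_S(\sigma)$. They have the same central charge. Write $\mathcal Q$ and $\P'$ for their respective slicings.

The object $S$ is simple in the heart $\P([0,1))$. Lemma \ref{twist} and the equation $\Phi_S(S[1])=S$ give $\P'((0,1])\subset\P([0,1))$. Any object of $\P([0,1))$ is built from copies of $S$ and an object of $\P((0,1))$, so it lies in the heart of $\sigma_{1+i\epsilon}$ for all small $\epsilon>0$. By Lemma \ref{heart} it then lies in the heart of $\sigma_{-1+i\epsilon}$. Letting $\epsilon\to0$ we obtain
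\[\P'((0,1])\subset\mathcal Q([0,1]).\]
Taking orthogonals gives $\mathcal Q(>0)\subset\P'(>0)$ and $\mathcal Q(<1)\subset\P'(\leq1)$.

Now take $E\in\P'((0,1])$ and a triangle $A\to E\to B$ with $A\in\mathcal Q((0,1])$ and $B\in\mathcal Q(0)$. The two inclusions show that $B\in\P'((0,1])$. But $Z_{-1}(B)\in\R_{\geq0}$, so $B=0$. The two hearts are therefore nested, hence equal. This proves the claim, and so $\Phi_S(\Sigma)=\Sigma$.
\qed
\medskip

It follows that $W$ preserves $R$, $\Delta$ and $\Omega$.

\subsection{}
In this subsection we assume that $\Sigma$ is irreducible, and determine the cone $I$. We use irreducibility in the following form.
\begin{equation}\label{irr}
\parbox{0.85\textwidth}{If $V\subset\LR$ is a subspace, and every $u\in R$ either lies in $V$ or is orthogonal to $V$, then $V\subset N$ or $V=\LR$.}
\end{equation}

\begin{lemma}\label{ade}
If $I\subset N$ then $I=N$ and $\Sigma$ is of ADE type.
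\end{lemma}

\begin{proof}
Here $R\setminus N=\Delta$, so $\Delta$ spans $\LR$. Suppose two roots satisfy $|(\delta,\delta')|\geq3$. They span a nondegenerate plane, in which their reflections produce infinitely many roots. A limit direction of these lies in $J$ but not in $N$, which is impossible. So the pairings between roots are bounded, and $\Delta$ has finite image in $\LR/N$.

Thus $W$ acts on $\LR/N$ through a finite group, and by \eqref{irr} it acts irreducibly. The invariant form is therefore definite, and it is negative on the roots. It follows that the image of $\Delta$ is an irreducible ADE root system.

Lift a system of simple roots to $\delta_1,\dots,\delta_r\in\Delta$. These generate a finite root system $\Delta_0\subset\Delta$, and each $\delta\in\Delta$ has the form $\alpha+n$ with $\alpha\in\Delta_0$ and $n\in N$. The vectors $n$ which occur span $N$. The product $s_\delta s_\alpha$ is the map $x\mapsto x-(x,\alpha)n$. Conjugating, we see that $W$ also contains $x\mapsto x-(x,\delta_1)n$. So $\delta_1+2n\in\Delta$ for all $n$ in a lattice which spans $N$. Taking limit directions gives $N\subset J$.

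Hence $I=N$. Central charges in $\Omega$ are injective on $N$, so $\dim N\leq2$.
\end{proof}

\begin{prop}\label{dich}
Suppose that $N=0$ and $I\neq0$. Then one of the following holds.
\begin{itemize}
\item[(a)] The form has signature $(2,\rho)$, and $I=\{x:(x,x)\geq0\}$.
\item[(b)] $I=C\cup-C$, where $C$ is a closed convex cone which has non-empty interior and contains no line.
\end{itemize}
\end{prop}

\begin{proof}
We first show that the interior $I^\circ$ is non-empty. Let $K\subset I$ be a convex cone of largest dimension, and let $V\neq0$ be its span. If $V\neq\LR$, then by \eqref{irr} there is a $u\in R\setminus V$ which is not orthogonal to $V$. Changing its sign, we may assume that $(u,x)>0$ for some $x\in K$. Since $R\subset I\cup\Delta$, Proposition \ref{semi} shows that $I$ contains
\[\{x+tu:x\in K,\ 0\leq t\leq(u,x)\}.\]
This is a convex cone of larger dimension, a contradiction.

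For $u\in I$ and $t\geq0$ the map $g_u^t$ has determinant $1+t(u,u)>0$, so it preserves $I^\circ$. Therefore
\begin{equation}\label{join}
x\in I^\circ,\ u\in I,\ (x,u)>0\quad\Longrightarrow\quad x+\R_{\geq0}u\subset I^\circ.
\end{equation}
We note two consequences.
\begin{itemize}
\item[(A)] If $x\in I^\circ$ and $0\neq u\in I$ are orthogonal, then their span lies in $I$. Indeed, we can approximate $x$ by points of $I^\circ$ which pair positively with $u$, or with $-u$, and $I$ is closed.
\item[(B)] If a positive definite plane $\Pi\subset I$ contains a nonzero point $x\in I^\circ$, then $\Pi\setminus0\subset I^\circ$. Indeed, by \eqref{join} the open half-plane $\{y\in\Pi:(x,y)>0\}$ lies in $I^\circ$, and we can repeat the argument.
\end{itemize}

Put $P=\{v\in I^\circ:(v,v)>0\}$. This is non-empty, because the form is non-negative on the open set $I^\circ$. There are now two cases.

\smallskip
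\emph{Case 1: there are orthogonal vectors $v\in P$ and $0\neq w\in I$.} By (A) the plane they span lies in $I$. Its isotropic vectors are multiples of $w$. Choose $u\in I$ with $(u,w)\neq0$. Since
\[(g_u^1x,g_u^1x)=(x,x)+\big(2+(u,u)\big)(u,x)^2,\]
the image of this plane under $g_u^1$ is a positive definite plane $\Pi\subset I$. It contains $g_u^1v\in I^\circ$, so $\Pi\setminus0\subset I^\circ$ by (B).

Now let $x\in I$ be any vector with $(x,x)>0$, and choose $0\neq y\in\Pi$ orthogonal to $x$. By (A) the positive definite plane spanned by $y$ and $x$ lies in $I$, and then $x\in I^\circ$ by (B). So $I$ meets the set $\{x:(x,x)>0\}$ in a non-empty subset which is both open and closed. This set is connected, since the form has at least two positive directions. Taking closures gives $I=\{x:(x,x)\geq0\}$.

The kernel of any $Z\in\Omega$ is therefore negative definite. It has codimension at most two, so the signature is $(2,\rho)$.

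\smallskip
\emph{Case 2: $(v,w)\neq0$ for all $v\in P$ and $0\neq w\in I$.} Fix $v\in P$ and put $C=\{u\in I:(v,u)\geq0\}$. This is a closed cone containing no line, and $I=C\cup-C$. Take nonzero $u,u'\in C$. By \eqref{join} we have $v+tu\in P$ for all $t\geq0$. So $(v+tu,u')$ never vanishes, and hence is positive. Applying \eqref{join} again gives $v+tu+tu'\in I$. Dividing by $t$ and letting $t\to\infty$ we find that $u+u'\in C$. Thus $C$ is convex.
\end{proof}

\subsection{}
It remains to deduce Theorem \ref{class} and its corollaries.

\medskip
\noindent{\bf Proof of Theorem \ref{class}.}
If $I\subset N$ we apply Lemma \ref{ade}. This includes the negative semi-definite case, because the form is non-negative on $I$. Otherwise $N=0$, and Proposition \ref{dich} applies. In case (a) of that result, the condition $\ker Z\cap I=0$ says that $\Re Z$ and $\Im Z$ span a positive definite plane. This is type (iii).

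In case (b) let $T$ be the open convex cone of real forms which are positive on $C\setminus0$. A central charge has no zeros on $C\setminus0$ precisely when it maps this set into an open half-plane. So $\Omega$ is the connected set $\C^*\cdot\{Z:\Re Z\in T\}$. A general point of $T$ lies in $\Oreg$, and we take $\sigma\in\Sigma$ above it. All its semistable objects have integer phase, so $\A=\P(0)$ is a heart of finite length.

We must identify $T$. It is $W$-invariant by Proposition \ref{semi}. Let $F$ be the cone of real forms which are non-negative on the simples of $\A$. Each element of $R$ is, up to sign, a sum of classes of simples. So Lemma \ref{hull} gives $F\subset\bar T$.

Conversely take $X\in T$. It is positive on the non-spherical simples, since their classes lie in $C$. Call a root positive if its $\sigma$-central charge is positive. By local finiteness $X$ is negative on only finitely many positive roots. By Proposition \ref{persist}, the reflection in a spherical simple $S$ permutes the positive roots other than $S$. So if $X(S)<0$, this reflection reduces the number of positive roots on which $X$ is negative. It follows that $T\subset W\cdot F\subset\bar T$, and $T$ is the interior of the Tits cone. This is type (ii). The types are distinct, because the domain in (iii) has no real points.

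Finally we consider the deck transformations. In each type, $\Omega$ is either a vector space or the product of a $\C^*$-orbit with a contractible space. This is clear in type (i) and standard in type (iii). In type (ii), fix $0\neq v\in C$; then the slice $Z(v)=1$ is star-shaped about any of its real points.

Thus $\pi_1(\Oreg)$ is generated by a loop in a $\C^*$-orbit together with meridians of the root hyperplanes. The first loop lifts to a path from $\sigma$ to $\sigma[\pm2]$. Now take a generic stability condition lying over a point close to a general point of the hyperplane $Z(\delta)=0$. It has a semistable object $S$ of class $\delta$. Since $\delta$ is primitive, $S$ is stable and hence spherical. The proof of Theorem \ref{cover}(c) shows that half of the meridian lifts to a path from $\sigma$ to $\Phi_S(\sigma)$. The other half lifts to the image of this path under $\Phi_S$.

The functors $[2]$ and $\Phi_S^2$ act trivially on $\Lambda$, so they are deck transformations. We have shown that the group they generate acts transitively on a fibre, which completes the proof.
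\qed

\begin{lemma}\label{split}
Suppose that $N=0$. If $\D$ is indecomposable then $\Sigma$ is irreducible. In general $\D$ is a finite direct sum of indecomposable categories, and $\Sigma$ is a product of components of their spaces of numerical stability conditions.
\end{lemma}

\begin{proof}
The set $R$ spans $\Lambda$. Suppose it is a union of two non-empty mutually orthogonal subsets, with spans $V_1$ and $V_2$. Then $\LR=V_1\oplus V_2$ and $\bar R\subset V_1\cup V_2$. Take $\sigma\in\Sigma$. Multiplying its central charge by $e^{i\pi t}$ on $V_1$, and fixing it on $V_2$, gives a path in $\Oreg$. Lift this to a path $\sigma_t$, for $t\in\R$.

Let $E$ be $\sigma$-stable. The set of $t$ for which $E$ is $\sigma_t$-stable is open. At a limit point of this set $E$ is semistable. By \eqref{euler} there are no extensions between its stable factors in $V_1$ and those in $V_2$. Since $E$ is indecomposable, they all lie in the same $V_i$, and so their central charges stay aligned as $t$ varies. By Lemma \ref{local} there can be only one factor. Thus $E$ is stable for all $t$.

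If $E$ and $F$ are stable with classes in $V_1$ and $V_2$ respectively, then their phase difference along the path takes all real values. Hence $\Hom^\bullet(E,F)=\Hom^\bullet(F,E)=0$, and $\D$ decomposes.

For the second statement, note that a decomposition of $\D$ splits both $\Lambda$ and $\Stab(\D)$. Each nonzero summand contributes to the rank of $\Lambda$, so we can use induction on this rank.
\end{proof}

\medskip
\noindent{\bf Proof of Corollary \ref{hodge}.}
By Lemma \ref{split} we can apply Theorem \ref{class} to any component $\Sigma$. Since $N=0$, in types (i) and (ii) the set $\Oreg$ has a real point, and so $\D$ has a heart $\A$ of finite length.

Let $Q$ be the injective hull of a simple object in the ind-completion of $\A$. Then $\Hom(H^0(-),Q)$ is a nonzero cohomological functor of finite type, so it is represented by an object $0\neq G\in\D$. For $A\in\A$ and $n\neq0$ we have $\Hom(A[n],G)=0$. So the lowest cohomology of $G$ is in degree $0$. By Serre duality $\Hom(G,A[n+2])=0$ for $n\neq0$, so the highest cohomology of $G$ is in degree $-2$. This is absurd, and therefore $\Sigma$ is of K3 type.

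Now suppose $(v,v)>0$. Choose a generic $\sigma=(Z,\P)\in\Sigma$ with $Z(v)\in\R_{>0}$. By Proposition \ref{invar} it is enough to find a $\sigma$-semistable object whose class is a positive multiple of $v$.

Take $0<\epsilon<\frac12$, and let $R_\epsilon$ be the set of $u\in R$ with $|\arg Z(u)|<\pi\epsilon$. Since $v\in I^\circ$, Lemma \ref{hull} shows that the closed convex cone generated by $R_\epsilon$ is a neighbourhood of $v$. So some positive multiple $mv$ is a sum of elements of $R_\epsilon$. By Theorem \ref{cover}(a), $mv$ is the class of an object $X\in\P((-\epsilon,\epsilon))$.

Write $A\to X\to B$ for the triangle with $A\in\P((0,\epsilon))$ and $B\in\P((-\epsilon,0])$. By the support property there are finitely many possible classes for $A$. Choose $X$ so that $\Im Z(A)$ is as small as possible and, subject to this, $\Re Z(A)$ is as large as possible. If $A=0$ then $X$ is semistable and we are done.

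Otherwise $A$ and $B$ are both nonzero. Apply the extension argument of Lemma \ref{fund} in the heart $\P((-\frac12,\frac12])$, with $\theta=\Im Z$ and with $\Re Z$ in place of the length. It shows that $\Hom^1(A,B)=0$, and so $(A,B)\leq0$.

Suppose this happens for a sequence of $\epsilon$ tending to zero. Rescale the classes of $A$ and $B$ so that $\Re Z=1$. After passing to a subsequence, they converge to points $a$ and $b$ in the convex hull of the compact set $\{x\in\bar R:Z(x)=1\}$. This set lies in $J$, since by genericity no root has real central charge. So $a$ and $b$ lie in the closed positive cone of $\ker\Im Z$, which has signature $(1,\rho)$. As $(a,b)\leq0$, they are proportional and isotropic. But $v$ is a linear combination of them, which contradicts $(v,v)>0$.
\qed

\medskip
\noindent{\bf Proof of Corollary \ref{contr}.}
By Lemma \ref{split} we may assume that $\Sigma$ is irreducible. Since $\Delta$ is empty, $\Sigma$ is of type (ii) or (iii) and covers $\Omega$. We saw that $\Omega$ is the product of a $\C^*$-orbit with a contractible space. The monodromy around this orbit is $[2]$, which has infinite order. So $\Sigma$ is the universal cover of $\Omega$, and is contractible.
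\qed

\begin{thebibliography}{99}

\bibitem{BKT} P. Baumann, J. Kamnitzer and P. Tingley, Affine Mirkovi\'c--Vilonen polytopes, Publ. Math. IH\'ES 120 (2014).

\bibitem{Ba} A. Bayer, A short proof of the deformation property of Bridgeland stability conditions, Math. Ann. 375 (2019).

\bibitem{BL} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, Stability conditions in families, Publ. Math. IH\'ES 133 (2021).

\bibitem{BV} A. Bondal and M. Van den Bergh, Generators and representability of functors in commutative and noncommutative geometry, Mosc. Math. J. 3 (2003).

\bibitem{Br1} T. Bridgeland, Stability conditions on triangulated categories, Ann. of Math. 166 (2007).

\bibitem{Br2} T. Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141 (2008).

\bibitem{Br3} T. Bridgeland, Stability conditions and Kleinian singularities, Int. Math. Res. Not. 2009, no. 21.

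\bibitem{CB} W. Crawley-Boevey, Geometry of the moment map for representations of quivers, Compositio Math. 126 (2001).

\bibitem{Da} B. Davison, Purity and 2-Calabi--Yau categories, Invent. Math. 238 (2024).

\bibitem{FLL} Y.-W. Fan, T.-J. Lee and C. Li, Contractibility of stability spaces of K3 categories I: A convexity criterion, arXiv:2612.42107.

\bibitem{HMS} D. Huybrechts, E. Macr\`i and P. Stellari, Stability conditions for generic K3 categories, Compos. Math. 144 (2008).

\bibitem{Ik} A. Ikeda, Stability conditions for preprojective algebras and root systems of Kac--Moody Lie algebras, arXiv:1402.1392.

\bibitem{Ka} V. Kac, Infinite root systems, representations of graphs and invariant theory, Invent. Math. 56 (1980).

\bibitem{Ki} A. King, Moduli of representations of finite-dimensional algebras, Quart. J. Math. 45 (1994).

\bibitem{OA} OpenAI, Harmonic heights and the Artin $K(\pi,1)$ conjecture, preprint (2026), github.com/openai/math.

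\bibitem{Ou} G. Ouchi, Connected components of spaces of stability conditions on twisted K3 surfaces, arXiv:2612.44494.

\bibitem{PPZ} A. Perry, L. Pertusi and X. Zhao, Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties, Geom. Topol. 26 (2022).

\bibitem{Ro} F. Rota, The stability manifold of local orbifold elliptic quotients, J. Lond. Math. Soc. 106 (2022).

\bibitem{ST} P. Seidel and R. Thomas, Braid group actions on derived categories of coherent sheaves, Duke Math. J. 108 (2001).

\bibitem{SY} Y. Sekiya and K. Yamaura, Tilting theoretical approach to moduli spaces over preprojective algebras, Algebr. Represent. Theory 16 (2013).

\bibitem{To} Y. Toda, Moduli stacks and invariants of semistable objects on K3 surfaces, Adv. Math. 217 (2008).

\bibitem{Yo} K. Yoshioka, Moduli spaces of stable sheaves on abelian surfaces, Math. Ann. 321 (2001).

\end{thebibliography}

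\end{document}
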